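\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{prob}[theo]{Problem}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}

\newcommand{\ZZZ}{\mathbf{Z}}
\newcommand{\QQQ}{\mathbf{Q}}
\newcommand{\RRR}{\mathbf{R}}
\newcommand{\FFF}{\mathbf{F}}
\newcommand{\wi}{\widetilde}
\newcommand{\ove}{\overline}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title[Nonsingular systems and local indicability]
{Nonsingular systems of equations and locally indicable overgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}\label{s:intro}

Let $G$ be a group and let $F$ be the free group on a set of unknowns $x_i$.
A {\it system of equations} over $G$ is a family of elements $r_j\in G*F$.
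A {\it solution} in an overgroup $\Gamma\supset G$ is a homomorphism
$G*F\to\Gamma$ which is the identity on $G$ and kills every $r_j$.
The system is called {\it nonsingular} if the vectors of exponent sums of the
unknowns in the words $r_j$ are linearly independent over $\QQQ$.
M.~Gerstenhaber and O.~Rothaus \cite{gr} proved that a finite nonsingular system
over a finite group has a solution in a finite overgroup.
J.~Howie \cite{howie1} proved in 1981 that a nonsingular system also has a solution
when $G$ is {\it locally indicable}, that is, when every non-trivial finitely
generated subgroup of $G$ maps onto $\ZZZ$.
A version modulo a prime is due to S.~Gersten \cite{gersten} and
S.~Krsti\'c \cite{krstic}.
A proof of solvability over all groups has recently been announced in
\cite{openai}; we do not use it.

Unlike the theorem of Gerstenhaber and Rothaus, Howie's theorem does not keep the
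solution in the class of the coefficient group. This leaves the following question:
{\it does every nonsingular system over a locally indicable group have a solution in
a locally indicable overgroup?}
For one equation the answer is positive, by the work of S.~Brodskii \cite{brodskii}
and Howie \cite{howie2} on one-relator products.
For systems, A.~Klyachko, M.~Mikheenko and V.~Roman'kov \cite{kmr} gave a positive
answer when $G$ has a finite subnormal series with torsion-free abelian factors.
However, a locally indicable group may have a non-trivial perfect commutator
subgroup. This happens for Thompson's group $F$ and for the group of a non-trivial
knot with trivial Alexander polynomial. As far as we know, for a general locally
indicable group it was not known whether the overgroup can even be chosen
torsion-free.

In this paper we answer the question positively, for all locally indicable groups
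and for systems of any cardinality (Theorem \ref{t:main}). The same proof gives the
analogue modulo a prime.

The result comes from a comparison of first homology groups, which is valid for an
arbitrary group $G$. Let $H=(G*F)/\langle\!\langle r_j\rangle\!\rangle$.
Theorem \ref{t:retraction} says that if a finitely generated subgroup $T$ of $G$ is
mapped into a finitely generated subgroup $S$ of $H$, then $T$ lies in a finitely
generated subgroup $B$ of $G$ whose first rational homology is a quotient of that of
$S$, compatibly with $T$. In particular
$$
b_1(B)\leq b_1(S).
$$
The proof uses Howie's towers of cyclic coverings \cite{howie1}. Howie lifts a disc
through the tower. We lift a complex carrying the first homology of $S$, and use the
homology which remains at the top.

We then show that the solution can be made compatible with orderings: every
Conradian left order on $G$ extends to a Conradian left order on the overgroup
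(Theorem \ref{t:orders}).

In Section \ref{s:twisted} the matrix of exponent sums is replaced by a twisted
Fox matrix, which allows us to treat some singular systems.
Section \ref{s:ribbon} gives an application to ribbon concordance.
The last section discusses the corresponding problem for left-orderable groups,
which we do not solve.

\section{Locally indicable groups}\label{s:li}

In this section we recall the description of the largest locally indicable quotient
of a group. This material is essentially known; see \cite{brodskii} and \cite{hs}.
We include a proof of the form which we need.

Throughout the paper $k$ denotes either $\QQQ$ or the field $\FFF_p$ with $p$
elements, where $p$ is a prime. The class of $g\in S$ in $H_1(S;k)$ is written $[g]$.

\begin{defi}
A group $S$ is {\it $k$-perfect} if $H_1(S;k)=0$. A group is
{\it locally $k$-indicable} if it has no non-trivial finitely generated $k$-perfect
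subgroup. For any group $G$ we denote by $A(G)$ the union of its finitely generated
$k$-perfect subgroups.
\end{defi}

Thus locally $\QQQ$-indicable means locally indicable. A group is locally
$\FFF_p$-indicable if each of its non-trivial finitely generated subgroups maps onto
$\ZZZ/p$.

A homomorphic image of a $k$-perfect group is $k$-perfect, and so is a group
generated by two $k$-perfect subgroups. Therefore $A(G)$ is a characteristic
subgroup, and every finite subset of $A(G)$ lies in a single finitely generated
$k$-perfect subgroup. Put
$$
\ove G=G/A(G).
$$
Every homomorphism $G\to H$ induces a homomorphism $\ove G\to\ove H$.

\begin{lemm}\label{l:lift}
Let $S$ be a finitely generated subgroup of $\ove G$, and let $E$ be a finite subset
of $G$ whose image lies in $S$. There is a finitely generated subgroup $S'$ of $G$
which contains $E$ and maps onto $S$, and for which $H_1(S';k)\to H_1(S;k)$ is an
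isomorphism. In particular, $\ove G$ is locally $k$-indicable.
\end{lemm}

\begin{proof}
Enlarge $E$ to a set $h_1,\dots,h_m\in G$ whose image generates $S$. The kernel of
the surjection $k^m\to H_1(S;k)$ is spanned by the exponent vectors of finitely many
words $R_1,\dots,R_l$ such that $R_j(h_1,\dots,h_m)\in A(G)$. These $l$ elements lie
in a finitely generated $k$-perfect subgroup $P$ of $G$. The group
$S'=\langle h_1,\dots,h_m,P\rangle$ maps onto $S$. Every element of $P$ vanishes in
$H_1(S';k)$. Hence the classes $[h_i]$ span $H_1(S';k)$ and satisfy the linear
relations given by the words $R_j$. This proves the first assertion.

If $S$ is $k$-perfect, then so is $S'$. Then $S'\subset A(G)$, and $S$ is trivial.
\end{proof}

We shall use two standard facts: a free product of locally indicable groups is
locally indicable (by the Kurosh subgroup theorem), and a locally indicable group is
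left-orderable \cite{bh}.

\section{Towers over nonsingular pairs}\label{s:towers}

\begin{defi}
Let $Y$ be a simplicial complex of dimension at most $2$ and let $X$ be a subcomplex.
The pair $(Y,X)$ is {\it $k$-nonsingular} if $H_2(Y,X;k)=0$.
\end{defi}

Neither complex is assumed to be finite or connected. Since there are no $3$-chains,
the condition says that the boundary operator is injective on $C_2(Y,X;k)$.
Put $C=\ZZZ$ if $k=\QQQ$, and $C=\ZZZ/p$ if $k=\FFF_p$.
The argument for the second part of the next lemma goes back to
J.~F.~Adams \cite{adams}; see also \cite{howie1}, \cite{gersten}.

\begin{lemm}\label{l:adams}
Let $(Y,X)$ be a $k$-nonsingular pair.
\begin{enumerate}
\item If $Y_1\subset Y$ is a subcomplex, then $(Y_1,Y_1\cap X)$ is $k$-nonsingular.
\item If $\wi Y\to Y$ is a regular covering with group $C$ and $\wi X$ is the
preimage of $X$, then $(\wi Y,\wi X)$ is $k$-nonsingular.
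\end{enumerate}
\end{lemm}

\begin{proof}
The first assertion holds because $C_*(Y_1,Y_1\cap X;k)$ is a subcomplex of
$C_*(Y,X;k)$.

For the second, let $t$ generate $C$ and put $u=t-1$. The ring $k[C]$ is either
$\QQQ[t,t^{-1}]$ or $\FFF_p[u]/(u^p)$. In both cases $\bigcap_j u^jk[C]=0$.
The complex $D_*=C_*(\wi Y,\wi X;k)$ is free over $k[C]$, and
$D_*/uD_*=C_*(Y,X;k)$. Suppose that $z\in D_2$ is a non-zero cycle. Write $z=u^jz'$
with $z'\notin uD_2$. Then $u^j\neq0$ and $u^j\partial z'=0$. The annihilator of
$u^j$ in $k[C]$ is contained in $uk[C]$, so $\partial z'\in uD_1$. Thus $z'$ reduces
to a non-zero cycle in $C_2(Y,X;k)$, a contradiction.
\end{proof}

The following is a form of Howie's maximal tower lifting \cite{howie1}.

\begin{lemm}\label{l:tower}
Let $(Y,X)$ be a $k$-nonsingular pair, let $Z$ be a finite connected simplicial
complex, and let $f:Z\to Y$ be a simplicial map. Then $f$ factors as a composition of
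simplicial maps
$$
Z\xrightarrow{\ f'\ }Y'\xrightarrow{\ q\ }Y
$$
such that
\begin{enumerate}
\item $f'$ is surjective, so that $Y'$ is finite and connected;
\item the pair $(Y',q^{-1}(X))$ is $k$-nonsingular;
\item $f'_*:H_1(Z;k)\to H_1(Y';k)$ is surjective.
\end{enumerate}
\end{lemm}

\begin{proof}
Factorizations with the first two properties exist: take $Y'=f(Z)$ and use
Lemma \ref{l:adams}. In any such factorization $Y'$ has no more vertices than $Z$.
Choose one for which the number of vertices of $Y'$ is maximal.

Suppose that (3) fails. The cokernel of $H_1(Z;\ZZZ)\to H_1(Y';\ZZZ)$ is then a
finitely generated abelian group whose tensor product with $k$ is non-zero. Hence it
maps onto $C$. So there is a connected regular covering $\wi Y'\to Y'$ with group $C$
to which $f'$ lifts. Let $Y''\subset\wi Y'$ be the image of a lift. By
Lemma \ref{l:adams}, the factorization $Z\to Y''\to Y$ again has properties (1)
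and (2).

The simplicial map $Y''\to Y'$ is surjective. By maximality it is bijective on
vertices, and therefore it is an isomorphism. Its inverse is a section of a connected
covering with more than one sheet, which is impossible.
\end{proof}

\section{The embedding theorem}\label{s:embedding}

Let $(Y,X)$ be a $k$-nonsingular pair and let $v$ be a vertex of $X$. Put
$G=\pi_1(X,v)$ and $H=\pi_1(Y,v)$, and let $\iota:G\to H$ be induced by the inclusion.

\begin{theo}\label{t:retraction}
Let $T\subset G$ and $S\subset H$ be finitely generated subgroups with
$\iota(T)\subset S$. Then there are a finitely generated subgroup $B$ of $G$
containing $T$ and a surjective linear map
$$
\pi:H_1(S;k)\to H_1(B;k)
$$
such that $\pi[\iota(g)]=[g]$ for every $g\in T$.
\end{theo}

\begin{proof}
Let $g_1,\dots,g_a$ generate $T$. Choose generators $s_1,\dots,s_m$ of $S$ with
$s_i=\iota(g_i)$ for $i\leq a$. Choose finitely many relations among the $s_i$ whose
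exponent vectors span the kernel of $k^m\to H_1(S;k)$. Let $Z$ be the complex of this
finite presentation, let $z$ be its base point, and let $Z_0\subset Z$ be the wedge
of the first $a$ circles.

There is a map $f:(Z,Z_0,z)\to(Y,X,v)$ which sends the $i$-th circle to a loop
representing $s_i$, and to a loop in $X$ representing $g_i$ if $i\leq a$.
The image of $\pi_1(Z,z)$ is $S$, and the induced map
\begin{equation}\label{f:ZS}
H_1(Z;k)\to H_1(S;k)
\end{equation}
is an isomorphism. After triangulating $Z$ and applying simplicial approximation to
this map of triples, we may assume that $f$ is simplicial.

Factor $f=q\circ f'$ as in Lemma \ref{l:tower}. Let $X'$ be the component of
$q^{-1}(X)$ which contains the connected set $f'(Z_0)$, and put
$$
B=q_*\,\pi_1(X',f'(z))\subset G .
$$
This group contains $g_1,\dots,g_a$. It is finitely generated because $X'$ is finite.

Since $H_2(Y',q^{-1}(X);k)=0$, the exact sequence of the pair shows that
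$H_1(q^{-1}(X);k)\to H_1(Y';k)$ is injective. The same is then true of its
restriction to the direct summand $H_1(X';k)$. As $k$ is a field, this restriction
has a linear left inverse $\rho$. Define $\pi$ as the inverse of \eqref{f:ZS}
followed by
$$
H_1(Z;k)\xrightarrow{\ f'_*\ }H_1(Y';k)\xrightarrow{\ \rho\ }
H_1(X';k)\xrightarrow{\ q_*\ }H_1(B;k).
$$
All three maps are surjective. For $i\leq a$ the image under $f'$ of the $i$-th circle
is a loop in $X'$ which $q$ takes to a representative of $g_i$. Therefore
$\pi[\iota(g_i)]=[g_i]$, and the formula for all $g\in T$ follows.
\end{proof}

\begin{coro}\label{c:injective}
We have $\iota^{-1}(A(H))=A(G)$. In other words, the homomorphism $\ove G\to\ove H$
is injective.
\end{coro}

\begin{proof}
We already know that $\iota(A(G))\subset A(H)$. Suppose that $\iota(g)\in A(H)$. Then
$\iota(g)$ lies in a finitely generated $k$-perfect subgroup $S$ of $H$. Apply
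Theorem \ref{t:retraction} with $T=\langle g\rangle$. The resulting group $B$ is
finitely generated and $k$-perfect, so $g\in A(G)$.
\end{proof}

We now return to equations. Call a system $(r_j)$ over a group $G$
{\it $k$-nonsingular} if its vectors of exponent sums are linearly independent over
$k$. Both the set of unknowns and the set of equations may be infinite.

Let $X$ be the complex of a presentation of $G$ with non-empty relators. Form $Y$ by
attaching to $X$ a loop for each unknown and a $2$-cell for each equation. Then
\begin{equation}\label{f:H}
\pi_1Y=H=(G*F)/\langle\!\langle r_j\rangle\!\rangle .
\end{equation}
The cellular boundary operator $C_2(Y,X;k)\to C_1(Y,X;k)$ is the matrix of exponent
sums. After subdivision, a $k$-nonsingular system therefore gives a $k$-nonsingular
pair.

\begin{theo}\label{t:main}
Every $k$-nonsingular system of equations over a locally $k$-indicable group $G$ has
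a solution in a locally $k$-indicable overgroup. One may take the overgroup to be
$\Gamma=\ove H$, where $H$ is the group \eqref{f:H}.
\end{theo}

\begin{proof}
The group $\Gamma$ is locally $k$-indicable by Lemma \ref{l:lift}, and the map
$G*F\to\Gamma$ kills every $r_j$. Since $A(G)=1$, Corollary \ref{c:injective} shows
that this map is injective on $G$.
\end{proof}

\begin{coro}\label{c:retraction}
In the situation of Theorem \ref{t:main}, let $T\subset G$ and $S\subset\Gamma$ be
finitely generated subgroups with $T\subset S$. Then there are a finitely generated
group $B$ with $T\subset B\subset G$ and a linear surjection
$\pi:H_1(S;k)\to H_1(B;k)$ such that $\pi[g]=[g]$ for all $g\in T$.
\end{coro}

\begin{proof}
By Lemma \ref{l:lift}, the group $S$ is the image of a finitely generated subgroup
$S'\subset H$ which contains $\iota(T)$ and satisfies $H_1(S';k)\cong H_1(S;k)$.
Apply Theorem \ref{t:retraction} to $T$ and $S'$.
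\end{proof}

Here are an example and two consequences. We take $k=\QQQ$.

\smallskip
{\bf 1.} The passage from $H$ to $\ove H$ is necessary. The system
$x^3=(xy)^2$, $y^5=(xy)^2$ is nonsingular, and here $H$ is the free product of $G$
with the binary icosahedral group.

\smallskip
{\bf 2.} Suppose that a nonsingular system over a locally indicable group $G$ has $m$
equations and $n$ unknowns. Choose $m$ unknowns for which the corresponding minor of
the matrix of exponent sums is non-zero. Let $F_0$ be the free group on the other
$n-m$ unknowns. The system is nonsingular over the locally indicable group $G*F_0$.
Hence the whole free product $G*F_0$ embeds in $\Gamma$.

\smallskip
{\bf 3.} Every locally indicable group $G$ embeds in a locally indicable group
$G_\infty$ such that each finite nonsingular system over $G_\infty$ has a solution in
$G_\infty$ itself. Indeed, put $G_0=G$. The union of all finite nonsingular systems
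over $G_i$, written in disjoint sets of unknowns, is nonsingular. Let $G_{i+1}$ be the
overgroup which Theorem \ref{t:main} gives for this union, and put
$G_\infty=\bigcup_i G_i$. If $G$ is countable, then so is $G_\infty$.

\section{Extension of Conradian orders}\label{s:orders}

In this section $k=\QQQ$. A left-invariant total order on a group is {\it Conradian}
if for all $f,g>1$ there is $n\geq1$ with $fg^n>g$. A group has such an order if and
only if it is locally indicable (\cite{conrad}, \cite{brodskii}; see also
\cite{navas}). We need the following result.

\begin{theo}[Conrad \cite{conrad}]\label{t:conrad}
Let $B$ be a non-trivial finitely generated group with a Conradian left order. There
is a non-zero homomorphism $\tau:B\to\RRR$ such that $\tau(b)\geq0$ for every $b>1$.
\end{theo}

\begin{theo}\label{t:orders}
Let $G$ be a group with a Conradian left order, and let $\Gamma$ be the overgroup
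given by Theorem \ref{t:main} for a nonsingular system over $G$. Then the order of
$G$ extends to a Conradian left order on $\Gamma$.
\end{theo}

\begin{proof}
Let $G^+$ be the set of positive elements of $G$. We first prove the following
assertion.
\begin{quote}
$(*)$ If a finite set $E\subset\Gamma$ generates a non-trivial group $S$, then there
is a non-zero homomorphism $\phi:S\to\RRR$ which is non-negative on $E\cap G^+$.
\end{quote}
If $E\cap G^+$ is empty, this is the local indicability of $\Gamma$. Otherwise apply
Corollary \ref{c:retraction} to $S$ and $T=\langle E\cap G^+\rangle$. The group $B$ is
non-trivial and inherits a Conradian order. Regard the homomorphism $\tau$ of
Theorem \ref{t:conrad} as a $\QQQ$-linear map $H_1(B;\QQQ)\to\RRR$, and put
$\phi(s)=\tau(\pi[s])$. Then $\phi\neq0$ because $\pi$ is surjective, and $\phi=\tau$
on $T$. This proves $(*)$.

The rest is a compactness argument of the kind used in \cite{bh} and \cite{navas}.
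We look for a function $\sigma:\Gamma\to\{-1,0,1\}$ such that, for all $f,g\in\Gamma$,
\begin{enumerate}
\item[(i)] $\sigma(g)=0$ if and only if $g=1$;
\item[(ii)] $\sigma(g^{-1})=-\sigma(g)$;
\item[(iii)] if $\sigma(f)=\sigma(g)=1$, then $\sigma(fg)=\sigma(g^{-1}fg^2)=1$;
\item[(iv)] if $g\in G^+$, then $\sigma(g)=1$.
\end{enumerate}
Given such a function, declare $f<g$ when $\sigma(f^{-1}g)=1$. This is a Conradian
left order which extends the order of $G$.

Each instance of (i)--(iv) involves finitely many values of $\sigma$, so it defines a
closed subset of the compact space $\{-1,0,1\}^\Gamma$. It is therefore enough to
define $\sigma$ on an arbitrary finite set $E\subset\Gamma$ in such a way that all
instances involving only elements of $E$ hold.

Put $E_1=E$. As long as $E_i$ contains a non-trivial element, choose
$\phi_i:\langle E_i\rangle\to\RRR$ by applying $(*)$ to $E_i$, and put
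$E_{i+1}=E_i\cap\ker\phi_i$. This is a proper subset of $E_i$, so the process stops.
For $g\in E\setminus\{1\}$ there is exactly one $i$ with
$g\in E_i\setminus E_{i+1}$; let $\sigma(g)$ be the sign of $\phi_i(g)$. Put
$\sigma(1)=0$. Then (i), (ii) and (iv) hold.

For (iii), suppose that $f$, $g$, $fg$ and $g^{-1}fg^2$ lie in $E$ and that
$\sigma(f)=\sigma(g)=1$. Let $i$ be the last index for which both $f$ and $g$ lie in
$E_i$. Each $\phi_j$ with $j<i$ vanishes on $\langle f,g\rangle$, so all four elements
lie in $E_i$. The numbers $\phi_i(f)$ and $\phi_i(g)$ are non-negative, and at least
one of them is positive. Hence
$$
\phi_i(fg)=\phi_i(g^{-1}fg^2)=\phi_i(f)+\phi_i(g)>0,
$$
as required.
\end{proof}

\section{Twisted Fox matrices and singular systems}\label{s:twisted}

Let $(r_j)$ be any system over $G$, let $H$ be the group \eqref{f:H}, and let
$\theta:H\to\Lambda$ be an epimorphism. We may think of $\theta$ as a solution of the
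system over a quotient of $G$. Consider the matrix
$$
J_\theta=\big(\theta(\partial r_j/\partial x_i)\big)
$$
over $k[\Lambda]$, where the Fox derivatives vanish on the elements of $G$. We say
that $\theta$ is {\it nondegenerate} if the rows of $J_\theta$, indexed by the
equations, are left linearly independent over $k[\Lambda]$. For $\Lambda=1$ this means
that the system is $k$-nonsingular.

\begin{theo}\label{t:twisted}
Suppose that $\theta$ is nondegenerate and that the group
$K=\ker(\theta\circ\iota)\subset G$ is locally $k$-indicable. Then the system has a
solution in an overgroup $\Gamma$ of $G$ which fits into an exact sequence
$$
1\to M\to\Gamma\to\Lambda\to1
$$
with $M$ locally $k$-indicable. In particular, if $k=\QQQ$ and $\Lambda$ is locally
indicable, left-orderable or torsion-free, then $\Gamma$ has the same property.
\end{theo}

\begin{proof}
Let $(Y,X)$ be the pair associated with the system, let $N=\ker\theta$, and let
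$(\wi Y,\wi X)$ be the covering pair with $\pi_1\wi Y=N$. The cellular boundary
operator $C_2(\wi Y,\wi X;k)\to C_1(\wi Y,\wi X;k)$ has matrix $J_\theta$, so this
pair is $k$-nonsingular. The component of $\wi X$ which contains the base point has
fundamental group $K$.

The subgroup $A(N)$ is characteristic in $N$, hence normal in $H$. Put
$\Gamma=H/A(N)$ and $M=\ove N$. If $g\in G$ and $\iota(g)\in A(N)$, then $g\in K$.
Corollary \ref{c:injective}, applied to $(\wi Y,\wi X)$, now gives $g\in A(K)=1$.
Thus $G$ embeds in $\Gamma$. For the last assertion, note that $M$ has each of the
three properties, and each is preserved by extensions.
\end{proof}

The {\it content} of a system is the presentation obtained by deleting all
coefficients from the words $r_j$. M.~Nitsche and A.~Thom \cite{nt} studied
solvability over Connes-embeddable groups in terms of coverings of the complex of this
presentation. We obtain a counterpart in which the overgroup is controlled.

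\begin{coro}
Suppose that the content of a system has an aspherical presentation complex and
presents a locally indicable group $\Lambda$. If $G$ is locally indicable, then the
system has a solution in a locally indicable overgroup of $G$.
\end{coro}

\begin{proof}
Let $\theta:H\to\Lambda$ be the map which kills $G$. Then $J_\theta$ is the boundary
operator on the $2$-chains of the universal covering of the content complex. It is
injective by asphericity, and Theorem \ref{t:twisted} applies.
\end{proof}

For example, this applies to every system obtained by inserting arbitrary coefficients
into the $n^2$ commutators $[x_a,y_b]$, where $1\leq a,b\leq n$. The content complex
is a product of two graphs, and $\Lambda$ is a product of two free groups. All the
exponent sums of such a system vanish.

\section{Relation with ribbon concordance}\label{s:ribbon}

Let $K_0$ and $K_1$ be knots in $S^3$, with groups $G_0$ and $G_1$. Write
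$K_0\leq K_1$ if there is a concordance in $S^3\times[0,1]$ from $K_0$ to $K_1$ whose
height function has no local maxima in the interior. Let $W$ be its exterior.
C.~Gordon \cite{gordon} observed that $W$ is obtained from a collar on the exterior of
$K_0$ by attaching $1$-handles and $2$-handles. He proved that $G_1\to\pi_1W$ is
surjective and that $G_0\to\pi_1W$ is injective. Our results sharpen the second
statement.

\begin{coro}
If $K_0\leq K_1$, then $G_0$ embeds in a locally indicable quotient $\Gamma$ of $G_1$.
Every Conradian left order on $G_0$ extends to a Conradian left order on $\Gamma$.
\end{coro}

\begin{proof}
The handles present $\pi_1W$ in the form \eqref{f:H} over $G_0$. The inclusion of the
exterior of $K_0$ in $W$ is a homology equivalence, so this system is nonsingular.
Knot groups are locally indicable \cite{howieshort}. Apply Theorems \ref{t:main} and
\ref{t:orders} with $k=\QQQ$ and $\Gamma=\ove{\pi_1W}$.
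\end{proof}

\section{An open problem}\label{s:problem}

Theorem \ref{t:orders} suggests the following question.

\begin{prob}\label{p:lo}
Does every nonsingular system over a left-orderable group have a solution in a
left-orderable overgroup?
\end{prob}

Our method does not answer it. A left-orderable group may contain a non-trivial
finitely generated perfect subgroup, and Theorem \ref{t:retraction} gives no
information when $B$ is such a subgroup.

A positive answer would have a consequence for $3$-manifolds. Let $W$ be a rational
homology cobordism from $M_0$ to $M_1$ built with handles of index $1$ and $2$, where
$M_0$ and $M_1$ are closed, connected and oriented, and $M_1$ is irreducible. Suppose
that $\pi_1M_0$ is non-trivial and left-orderable. Then $\pi_1W$, and hence
$\pi_1M_1$, would have a non-trivial left-orderable quotient. By a theorem of
S.~Boyer, D.~Rolfsen and B.~Wiest \cite{brw}, the group $\pi_1M_1$ would then be
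left-orderable itself.

\end{document}
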